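\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem*{mt}{Main Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\half}{\tfrac12}
\newcommand{\real}{\mathop{\rm Re}}

\title{Sharp Transitions for Shifted Convolution Sums\\ and a Wilton Bound in Degree Four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Petrow found a transition at $Y^2\asymp X$ in the average over $h\le Y$ of smoothed shifted convolution sums of length $X$. He left open whether a sharp cut-off produces singularities in the transition function, as it does for the Jacobi symbol. We prove the asymptotic formula with a sharp cut-off. The derivative of the transition function is H\"older continuous of every order below $1/2$, and it has singularities of square-root size at a dense set of rationals exactly when the form has complex multiplication. The main ingredient is the bound $\sum_{n\le N}\lambda_f(n)\lambda_g(n)e(\beta\sqrt n)\ll\beta^{1/2}N^{3/4+\eps}$, uniform for $\beta\ge1$, in which $3/4$ is best possible. The method also gives infinitely many critical zeros of $L(s,f\times g)$, with no condition on the conductor.
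\end{abstract}
\maketitle

Let $f$ be a holomorphic newform of weight $k\ge4$, level $q$ and trivial character. Write
\[f(z)=\sum_{n\ge1}n^{\frac{k-1}2}\lambda_f(n)e(nz),\qquad\lambda_f(1)=1,\qquad e(z)=e^{2\pi iz}.\]
We are concerned with the sharply truncated sum
\[S_f(X,Y)=\sum_{1\le h\le Y}\sum_{n\le X}\lambda_f(n)\lambda_f(n+h).\]
For $q=1$, Petrow \cite{Pe} evaluated this sum with a smooth weight on $n$. His main term is $X$ times a smooth function of $Y^2/X$. The model for his result is a theorem of Conrey, Farmer and Soundararajan \cite{CFS} on sharply truncated double sums of Jacobi symbols. Their transition function is $C^1$, but fails to be twice differentiable at a dense set of rationals. Petrow raised the possibility that $S_f(X,Y)$ behaves similarly. We find that the singularities detect complex multiplication (CM).

Let $\mathfrak c_f$ be the mean value of $\lambda_f(n)^2$. For $\alpha>0$ put
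\[C_f(\alpha)=-\frac{\mathfrak c_f}2+\frac1{2\pi}\sum_{n\ge1}\frac{\lambda_f(n)^2}n\int_0^1\sin\Big(2\pi\sqrt{\frac{\alpha n}{qy}}\Big)\,dy.\]
The integral is $O_\alpha(n^{-1/2})$, so the series converges absolutely. The following is a consequence of the Main Theorem, which is stated in section 4.

\begin{cor}\label{c1}
There is $\delta>0$ such that
\[S_f(X,Y)=C_f(Y^2/X)\,X+O(X^{1-\delta}),\]
uniformly for $Y^2/X$ in compact subsets of $(0,\infty)$. Moreover:
\begin{itemize}
\item $C_f$ is differentiable, and $C_f'$ is locally H\"older continuous of every order less than $1/2$.
\item If $f$ has CM, there is a set of rationals $\alpha_0$, dense in $(0,\infty)$, for which
\[\limsup_{\alpha\to\alpha_0}\frac{|C_f'(\alpha)-C_f'(\alpha_0)|}{|\alpha-\alpha_0|^{1/2}}>0.\]
\item If $f$ does not have CM, then $C_f'(\alpha)-C_f'(\alpha_0)=O_{\alpha_0}(|\alpha-\alpha_0|^{1/2+\delta})$ as $\alpha\to\alpha_0$, for every rational $\alpha_0>0$.
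\end{itemize}
\end{cor}

The newform of weight $4$ and level $9$ has CM, while no form of level one does. For forms without CM we do not decide whether $C_f''$ exists at any given point.

Behind Corollary \ref{c1} is the estimate
\begin{equation}\label{wilton}
\sum_{n\le N}\lambda_f(n)\lambda_g(n)e(\beta\sqrt n)\ll|\beta|^{1/2}N^{3/4+\eps}\qquad(|\beta|\ge1)
\end{equation}
for two newforms $f,g$. For comparison, Huang, Sun and Zhang \cite{HSZ} obtain $N^{3/4+2\gamma/5+\eps}$ for the twist by $e(\beta n^\gamma)$ when $5/12<\gamma<5/8$. They have to exclude $\gamma=1/2$, near which their exponent is $19/20$. At $\gamma=1/2$ the functional equation merely returns a sum of the same length. For fixed $\beta$ and smooth weights, \eqref{wilton} is the bound that the Lindel\"of hypothesis for $L(s,f\times g)$ would give through Lemma \ref{mellin} below.

Wilton \cite{Wi} proved a uniform bound for additive twists of Ramanujan's function, and showed that its $L$-function has infinitely many critical zeros. Our method has the same consequence in degree four.

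\begin{cor}\label{c2}
Let $f,g$ be holomorphic newforms of weights at least $3$, of any levels and characters, not both with CM. For every large $T$, the function $L(\half+it,f\times g)$ has a zero of odd order with $T\le t\le2T$.
\end{cor}

No arithmetic condition is placed on the conductor. For critical zeros in degrees two and three, on average over twists, see \cite{CKLT}.

Implied constants may depend on $f$, $g$ and $\eps$. The letter $\delta$ denotes a positive constant that may change from line to line, and $\eta>0$ is a sufficiently small absolute constant. We write $\|V\|_j$ for the $C^j$ norm and $\tau$ for the divisor function.

\section{Connections between the results via Hardy's function}

This section is motivation and is not used in the proofs.

Petrow's transition function is an inverse Mellin transform of
\[\frac{L(s,f\times f)}{\zeta(2s)}\,\frac{\Gamma(s-\frac12)}{\Gamma(2-s)}\,\Gamma(s+k-1).\]
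The last factor comes from his smooth weight, and a sharp cut-off formally replaces it by $1/s$. On the critical line, the remaining gamma quotient has the phase that turns $L(\half+it,f\times f)$ into its real-valued Hardy function $Z(t)$. So the regularity of $C_f$ is a question about the Fourier transform of $Z$. Hardy's method for finding critical zeros needs the same transform at a single point.

For an $L$-function of degree $D$, this Fourier transform is the twist of the coefficients by $e(\beta n^{2/D})$. The case $D=1$ gives the theta sums in \cite{CFS}. The case $D=2$ gives Wilton's sums, and $D=4$ gives \eqref{wilton}.

To estimate \eqref{wilton} we expand $f$ in Poincar\'e series and apply Voronoi summation to $g$. The resulting identity is known from work on first moments, in particular that of Goldfeld and Zhang \cite{GZ}. Our observation is that both Bessel kernels in it oscillate in the same variable $\sqrt n$ as the twist. Hence the dual sum collapses onto a thin set. For $\beta\asymp1$ and $q=1$, it has the shape
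\[N^{1/4}\sum_{u\asymp\sqrt N}\ \sum_{v=\beta^2u/4+O(1)}\lambda_g(uv+m),\qquad m=O(1).\]
Deligne's bound now gives $N^{3/4+\eps}$. If $\beta^2$ is a quadratic irrational, the pairs $(u,v)$ are well distributed in residue classes, and a sieve gains a power of $\log N$. If $\beta^2$ is rational, we meet sums of $\lambda_g$ over quadratic polynomials, as in Blomer \cite{Bl08} and Templier--Tsimerman \cite{TT}. These can have a main term only when $g$ has CM. The rational case is related to Motohashi's formula \cite{Mo}, its generalization by Kwan \cite{Kw}, and Nelson's decomposition of $|\theta|^2$ \cite{Ne}.

\section{Preliminaries}

From now on $f$ and $g$ are newforms of weights $k\ge3$ and $l\ge2$, and $q$ is the least common multiple of their levels. We regard their characters $\chi_f,\chi_g$ as characters modulo $q$, and put $\chi=\chi_f\chi_g$. We use Deligne's bound $|\lambda(n)|\le\tau(n)$ freely.

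Poincar\'e series span the space of cusp forms \cite[Chapter 14]{IK}. So $\lambda_f$ is a finite linear combination of the sequences
\begin{equation}\label{poincare}
p_m(n)=\mathbf 1_{m=n}+2\pi i^{-k}\sum_{q\mid c}\frac1c\sideset{}{^*}\sum_{a\bmod c}\chi_f(a)e\Big(\frac{ma+n\bar a}c\Big)J_{k-1}\Big(\frac{4\pi\sqrt{mn}}c\Big).
\end{equation}
For $q\mid c$, $(a,c)=1$ and $F\in C_c^\infty(0,\infty)$, the Voronoi formula \cite[Appendix A]{KMV} reads
\begin{equation}\label{voronoi}
\sum_n\lambda_g(n)e\Big(\frac{n\bar a}c\Big)F(n)=\frac{2\pi i^l\chi_g(a)}c\sum_r\lambda_g(r)e\Big(-\frac{ra}c\Big)\int F(x)J_{l-1}\Big(\frac{4\pi\sqrt{rx}}c\Big)dx.
\end{equation}
For an integer $\nu\ge1$ we may write
\begin{equation}\label{bessel}
J_\nu(2\pi x)=\sum_\pm e(\pm x)\omega_\pm(x),\qquad x^j\omega_\pm^{(j)}(x)\ll_j\min(x^\nu,x^{-1/2}).
\end{equation}

We need one fact about the metaplectic group $Mp_2(\R)$. Let $n(t)$, $\bar n(t)$ and $a(y)$ be the standard lifts of the upper and lower unipotent matrices and of $\mathrm{diag}(y^{1/2},y^{-1/2})$. Consider the genuine $L^2$ functions on a congruence quotient of $Mp_2(\R)$ that are orthogonal to all unary theta functions. This space has no residual spectrum \cite{GPS}. The Shimura correspondence \cite{Wa} doubles spectral parameters, so by \cite{KS} its non-tempered constituents are complementary series with parameter at most $7/128$ (compare \cite{TT}). The standard bounds for matrix coefficients \cite{CHH,Ra} then give
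\begin{equation}\label{decay}
\langle a(y)\Phi,\Psi\rangle\ll y^{\frac12-\frac7{128}-\eps}\,\mathcal S(\Phi)\mathcal S(\Psi)\qquad(0<y\le1).
\end{equation}
Here $\mathcal S$ is a Sobolev norm of fixed order. The bound holds in any direct sum of such spaces, with a constant independent of the level.

For Corollary \ref{c1}, where $f$ has trivial character, we use the classical estimates
\begin{equation}\label{classical}
\sum_{n\le x}\lambda_f(n)e(n\xi)\ll x^{\frac12+\eps},\qquad\sum_{n\le x}\lambda_f(n)\ll x^{\frac13+\eps},\qquad\sum_{n\le x}\lambda_f(n)^2=\mathfrak c_fx+O(x^{\frac35}),
\end{equation}
the first being uniform in $\xi$. We also use Jutila's mean square bound
\begin{equation}\label{jutila}
\int_{X-U}^X\Big|\sum_{x<n\le x+H}\lambda_f(n)\Big|^2dx\ll X^\eps(HU+X)\qquad(1\le H\ll\sqrt X\ll U\le X/2).
\end{equation}
It is proved in \cite{Ju} for the divisor function from the truncated Voronoi formula, and the proof for $f$ is the same. Finally, suppose $W$ is supported in $[X/L,X]$ and $W^{(j)}\ll_j(L/X)^j$. Then \cite{Bl04} (see also \cite{BH}) gives
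\begin{equation}\label{blomer}
\sum_n\lambda_f(n)\lambda_f(n+h)W(n)\ll L^{O(1)}X^{\frac12+\frac7{64}+\eps}\qquad(1\le h\le X).
\end{equation}

Throughout, $V$ is smooth and supported in $[1,2]$, and
\[K(x)=e(\beta\sqrt x)\,V(\sqrt{x/N}),\qquad T=|\beta|\sqrt N.\]
We study the two sums
\[\Sigma(\beta,N)=\sum_{d,n\ge1}\chi(d)\lambda_f(n)\lambda_g(n)K(d^2n),\qquad\Sigma^*(\beta,N)=\sum_{n\ge1}\lambda_f(n)\lambda_g(n)K(n).\]
They vanish for $N<1/4$, and they are related by
\begin{equation}\label{mobius}
\Sigma^*(\beta,N)=\sum_d\mu(d)\chi(d)\,\Sigma(d\beta,N/d^2).
\end{equation}
Every term here has the same value of $T$. Complex conjugation changes the sign of $\beta$, so we may choose that sign as we please.

\begin{lemma}\label{mellin}
Let $D(s)=\sum b(n)n^{-s}$ be $L(s,f\times g)$ or $\sum|\lambda_f(n)|^2n^{-s}$. Fix $V$ and $\beta<0$, and put $\alpha=\beta^2/4$. There is a constant $c\ne0$ such that
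\[\sum_nb(n)K(n)=c\int D(\half+it)\Big(\frac t{2\pi e}\Big)^{2it}\alpha^{-it}\,t^{1/2}V\Big(\frac t{\pi T}\Big)dt+O(T^{1+\eps}).\]
\end{lemma}
\begin{proof}
Apply Mellin inversion and move to $\real s=\half$. A pole at $s=1$ contributes a multiple of $\int K$, which is negligible. The substitution $y=2\pi\sqrt{\alpha x}$ gives
\[\int K(x)x^{-\frac12+it}dx=\frac{(4\pi^2\alpha)^{-it}}{\pi\sqrt\alpha}\int V\Big(\frac y{\pi T}\Big)e^{2i(t\log y-y)}dy.\]
The last integral decays faster than any power of $T+|t|$ unless $t\asymp T$. In that range, by stationary phase, it equals $e(-\frac18)\sqrt{\pi t}\,(t/e)^{2it}V(t/\pi T)+O(T^{-1/2})$. Finally, $\int_0^T|D(\half+it)|dt\ll T^{3/2+\eps}$ by the approximate functional equation and the mean value theorem for Dirichlet polynomials.
\end{proof}

\section{Proof of Theorem}

In the first three subsections we assume $N\ge1/4$ and $\beta\ge\beta_0$, where $\beta_0>0$ is fixed.

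\subsection{Poincar\'e Series}

Put
\[A=\frac{2\sqrt{mN}}{qu},\qquad R=\frac{2\sqrt{(m+uv)N}}{qu},\qquad G(v)=\sum_{b\bmod q}\chi(b)e(-bv/q).\]

\begin{lemma}\label{identity}
We have
\[\sum_{d,n}\chi(d)p_m(n)\lambda_g(n)K(d^2n)=\lambda_g(m)\sum_d\chi(d)K(d^2m)+\frac{4\pi^2i^{l-k}}{q^2}\sum_{u\ge1}\sum_{v>-m/u}\frac{G(v)\lambda_g(m+uv)}uI(u,v),\]
where
\[I(u,v)=2N\int yV(y)e(Ty)J_{k-1}(2\pi Ay)J_{l-1}(2\pi Ry)\,dy.\]
\end{lemma}
\begin{proof}
Insert \eqref{poincare}, which converges absolutely since $k\ge3$. Apply \eqref{voronoi} to the sum over $n$, and replace $x$ by $x/d^2$ in the integral. With $j=cd$, the term indexed by $(d,c,r)$ is $4\pi^2i^{l-k}\lambda_g(r)$ times
\[\frac1{j^2}\sideset{}{^*}\sum_{a\bmod c}\chi(ad)e\Big(\frac{(m-r)ad}j\Big)\int K(x)J_{k-1}\Big(\frac{4\pi\sqrt{mx}}j\Big)J_{l-1}\Big(\frac{4\pi\sqrt{rx}}j\Big)dx.\]
Fix $j=qu$. As $d$ runs over the divisors of $j$ prime to $q$, and $a$ over the reduced classes modulo $j/d$, the product $b=ad$ runs once over the classes modulo $j$ prime to $q$. The sum $\sum_{b\bmod j}\chi(b)e((m-r)b/j)$ equals $uG(v)$ if $r=m+uv$ with $v\in\Z$, and vanishes otherwise. It remains to put $x=Ny^2$.
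\end{proof}

The first term on the right is $O(\|V\|_0\sqrt N)$. To bound $I(u,v)$, insert \eqref{bessel} and integrate by parts four times. Since $A\ll R$, we have $T\ll(1+R)(1+|T\pm A\pm R|)$ for all choices of signs. Therefore
\begin{equation}\label{Ibound}
I(u,v)\ll\|V\|_4\frac N{\sqrt T}\min(A^2,A^{-1/2})\sum_\pm(1+|\sigma_\pm|)^{-7/2},\qquad\sigma_\pm=R-|T\pm A|.
\end{equation}

Note that $A\ll T$. Given $u$ and $s\in\Z$, the number of $v$ with $s\le\sigma_\pm<s+1$ is
\[\ll1+(T+|s|)u/N\ll\beta(1+|s|)(1+A^{-1}),\]
and these $v$ satisfy $m+uv\ll(T+|s|)^2A^{-2}$. Also $\beta NT^{-1/2}=(NT)^{1/2}$. By Deligne's bound, a given $s$ and a given dyadic range of $A$ therefore contribute
\[\ll\|V\|_4(NT)^{1/2}T^\eps\min(A^{1-\eps},A^{-1/2})(1+|s|)^{-2}.\]
Summing over $s$ and the dyadic ranges proves the following.

\begin{prop}\label{uniform}
Uniformly for $\beta\ge\beta_0$, we have $\Sigma(\beta,N)\ll\|V\|_4(NT)^{1/2}T^\eps$.
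\end{prop}

Put $P=T^\eta$. The same argument shows that the ranges
\begin{equation}\label{discard}
A<1/P,\qquad A>P,\qquad|s|>P
\end{equation}
contribute $O(\|V\|_4(NT)^{1/2}P^{-1/3})$. We may discard them in the next two subsections.

\subsection{Quadratic Irrationals}

Suppose that $g$ does not have CM and that $\beta_0^2$ is a quadratic irrational. Let $\beta=\beta_0\sqrt\ell$ with $\ell\le T^\eta$ a positive integer.

Put $\gamma_s=q(T+s)/2\sqrt N$. Outside \eqref{discard}, the conditions $U<u\le2U$ and $s\le\sigma_\pm<s+1$ describe the trapezoid
\[\mathcal B:\qquad U<u\le2U,\qquad\gamma_s^2u\pm2\gamma_s\sqrt m\le v<\gamma_{s+1}^2u\pm2\gamma_{s+1}\sqrt m.\]
Its area is $|\mathcal B|\asymp\beta U^2/\sqrt N=T^{1+O(\eta)}$, and it lies in the strip $|v-\gamma_0^2u|\le T^{O(\eta)}$.

The next lemma combines the method of Erd\H os \cite{Er} with the fact that $|\lambda_g(p)|$ is less than $1$ on average, an idea going back to \cite{EMS}.

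\begin{lemma}\label{sieve}
We have $\sum_{(u,v)\in\mathcal B\cap\Z^2}|\lambda_g(m+uv)|\ll|\mathcal B|(\log T)^{-\delta}$.
\end{lemma}
\begin{proof}
Choose coprime $a,c$ with $1\le c\le\sqrt T$ and $|c\gamma_0^2-a|\le T^{-1/2}$. As $\gamma_0^2$ is $\ell$ times a fixed quadratic irrational, $c\gg\sqrt T/\ell$. Choose $1\le c'\le c$ and $a'$ with $ca'-ac'=1$. Then $|c'\gamma_0^2-a'|\ll\ell T^{-1/2}$. In the unimodular coordinates $(cv-au,c'v-a'u)$, the convex set $\mathcal B$ has diameter $\ll T^{1/2+O(\eta)}$.

Let $\mathbb E$ denote the average over $n=m+uv$ with $(u,v)\in\mathcal B\cap\Z^2$. Counting lattice points in residue classes gives $\#(\mathcal B\cap\Z^2)\sim|\mathcal B|$ and
\begin{equation}\label{level}
\mathbb E\,\mathbf 1_{d\mid n}=\varrho(d)+O(d^2T^{-1/2+O(\eta)}).
\end{equation}
Here $\varrho$ is multiplicative, $\varrho(d)\le\tau(d)/d$, and $\varrho(p)=1/p+O(1/p^2)$.

Put $z=T^{1/(\log\log T)^2}$ and $D=T^{1/20}$. Write $n=n_1n_2$, where $n_1$ collects the prime factors up to $z$. Since $n\le T^3$, Landreau's inequality \cite{La} gives $\tau(n)^j\ll_j\sum_{d\mid n,\,d\le D}\tau(d)^{O_j(1)}$, and likewise for $n_2$. By \eqref{level},
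\[\mathbb E\,\tau(n)^6\ll(\log T)^{O(1)},\qquad\mathbb E\,\tau(n_2)^3\ll(\log\log T)^{O(1)}.\]
If $n_1>D$, then $n$ has a $z$-smooth divisor in $(D,zD]$. By \eqref{level} and Rankin's trick, this happens with probability $O_B((\log T)^{-B})$ for every $B$.

Write $|\lambda_g|^{3/2}=1*\xi$. If $n_1\le D$, then $|\lambda_g(n_1)|^{3/2}=\sum_{d\mid n_1,\,d\le D}\xi(d)$. In all cases both sides are at most $\tau(n)^3$ in absolute value, so by Cauchy--Schwarz the $n$ with $n_1>D$ are negligible. Apply \eqref{level} and complete the sum over $d$ by Rankin's trick. This gives
\[\mathbb E|\lambda_g(n_1)|^{3/2}\ll\exp\Big(\sum_{p\le z}\frac{|\lambda_g(p)|^{3/2}-1}p\Big)+\frac1{\log T}.\]
By the Sato--Tate theorem \cite{BGHT}, $|\lambda_g(p)|^{3/2}$ has mean less than $1$. So the right side is $O((\log T)^{-\delta})$. H\"older's inequality, applied to $|\lambda_g(n)|\le|\lambda_g(n_1)|\tau(n_2)$, finishes the proof.
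\end{proof}

Insert this in \eqref{Ibound}. The trapezoid $\mathcal B$ contributes
\[\ll\|V\|_4(NT)^{1/2}(\log T)^{-\delta}\min(A,A^{-3/2})(1+|s|)^{-7/2}.\]
This is summable over $s$ and dyadic $U$, and we obtain the following.

\begin{prop}\label{irrational}
Under the hypotheses of this subsection, $\Sigma(\beta,N)\ll\|V\|_4(NT)^{1/2}(\log T)^{-\delta}$ for $T\ge2$.
\end{prop}

\subsection{Theta Series}

We again suppose that $g$ does not have CM. As in \cite{TT}, we view a sum over a quadratic polynomial as a Fourier coefficient of $g\bar\theta$. Because of \eqref{mobius} we need good dependence on the leading coefficient. We get it by treating all residue classes at once.

\begin{lemma}\label{theta}
Let $\nu>0$ with $\nu^2\in\Z$, and put $\Lambda=\nu\Z$ and $\Lambda^*=(2\nu)^{-1}\Z$. Let $1\le B\le X/10$. For each $b\in\Lambda^*/\Lambda$, let $\Delta_b\equiv-b^2\pmod1$ with $|\Delta_b|\le B$. Let $W_b$ be smooth and supported in $[\half,3]$, with $\|W_b\|_j\le1$ for a sufficiently large absolute $j$. Then
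\[\sum_{b\in\Lambda^*/\Lambda}\Big|\sum_{x\in b+\Lambda}\lambda_g(x^2+\Delta_b)W_b(x/X)\Big|^2\ll B^{O(1)}\nu X^{1+\frac7{32}+\eps}.\]
\end{lemma}
\begin{proof}
Let $\mathbf g$ be the lift of $g$ to $SL_2(\R)$. For a Schwartz function $\phi$, let $\theta_b$ be the theta function on $Mp_2(\R)$ attached to $\phi$ and $b+\Lambda$. With $\omega(x)=x^{(l-1)/2}e^{-2\pi x}$, we have
\[\mathbf g(n(t)a(y))=y^{\frac12}\sum_r\lambda_g(r)\omega(ry)e(rt),\qquad\theta_b(n(t)a(y))=y^{\frac14}\sum_{x\in b+\Lambda}\phi(x\sqrt y)e(x^2t).\]
Put $\Phi_b=\mathbf g\bar\theta_b$ and $y=X^{-2}$. Then
\begin{equation}\label{coefficient}
\int_0^1\Phi_b(n(t)a(y))e(-\Delta_bt)\,dt=y^{\frac34}\sum_{x\in b+\Lambda}\lambda_g(x^2+\Delta_b)\,\omega((x^2+\Delta_b)y)\,\bar\phi(x/X).
\end{equation}
Expand $W_b(x)/\omega(x^2+\Delta_by)$ as a Fourier integral. By Minkowski's inequality, it suffices to bound \eqref{coefficient} in $\ell^2(\Lambda^*/\Lambda)$ when $\bar\phi(x)=\phi_0(x)e(\xi x)$, with $\phi_0$ a fixed bump function. We may lose a fixed power of $1+|\xi|$, and we suppress such factors.

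The vector $(\theta_b)$ transforms under $Mp_2(\Z)$ by a unitary representation that is trivial on a congruence subgroup \cite[\S1]{Sh}. Hence $\sum_b|\theta_b|^2$ is $SL_2(\Z)$-invariant. At height $Y$ in the standard fundamental domain, $\max_b|\theta_b|\ll Y^{1/4}$ and $\sum_b|\theta_b|\ll\nu Y^{1/4}$. Since $\mathbf g$ decays rapidly at the cusps, the vector $\Phi=(\Phi_b)$ has length $O(\sqrt\nu)$ everywhere. The same holds for each of its Lie derivatives.

Each $\Phi_b$ is orthogonal to every unary theta function $\theta'$. Indeed, $\theta_b\theta'$ is a theta function of a binary quadratic form, and only dihedral cusp forms can pair non-trivially with such a function. So \eqref{decay} applies to $\Phi$, in the Hilbert space of vector-valued $L^2$ functions with the same transformation law under $\Gamma_0(q)$.

Take a unit vector $(c_b)$. Put $\mathbf c(t)=(c_be(\Delta_bt))_b$ and $E(y)=\int_0^1\langle\Phi(n(t)a(y)),\mathbf c(t)\rangle dt$. The integrand is periodic in $t$. Fix $\kappa_0\in C_c^\infty(\R)$ whose integer translates sum to $1$. Since $\bar n(v)a(y)=a(y)\bar n(vy)$, for $\kappa\in C_c^\infty(-1,1)$ we have
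\[\int\kappa(s)E(e^sy)ds=\iiint\kappa_0(t)\kappa(s)\kappa_0(v)\big\langle\Phi(n(t)a(e^s)\bar n(v)a(y)),\mathbf c(t)\big\rangle\,dt\,ds\,dv+O(\|\kappa\|_0\,y\sqrt\nu).\]
The triple integral equals $\langle a(y)\Phi,\Psi\rangle$, where $\Psi$ is the periodization of a smooth function supported in a fixed compact set. We have $\mathcal S(\Psi)\ll B^{O(1)}\|\kappa\|_{O(1)}$. The same reasoning applies to every derivative of $s\mapsto E(e^sy)$, on replacing $\Phi$ by a Lie derivative. So \eqref{decay} bounds this function and its derivatives as distributions of one fixed order, and hence bounds it pointwise:
\[E(y)\ll B^{O(1)}\sqrt\nu\,y^{\frac12-\frac7{128}-\eps}.\]
Take the supremum over $(c_b)$ and divide by $y^{3/4}$.
\end{proof}

Now suppose that $M\beta^2\in\Z$ for a fixed positive integer $M$. Put $\alpha=q^2\beta^2/4$. In Lemma \ref{identity} write $v=\alpha u+\rho$, so that $\rho\in(4M)^{-1}\Z$. Restrict smoothly to $U\le u\le2U$, where by \eqref{discard} we may assume $P^{-1}\ll A\ll P$.

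We have $R^2-T^2=4N\rho/(q^2u)+A^2$ and $N/u\asymp AT/\beta$. If $|\rho|>\beta P^3$, then $|R-T|\gg P^2$, and we are in \eqref{discard}. If $|\rho|\le\beta P^3$, then $(u\partial_u)^j(R-T)\ll_jP^4$ for $j\ge0$, with $\rho$ held fixed. Insert \eqref{bessel} for $J_{l-1}$. The part with phase $e((T+R)y)$ is negligible. What remains of $I(u,v)/u$ has the form
\[\frac N{U\sqrt T}\,W_\rho(u/U),\qquad\|W_\rho\|_j\ll_j\|V\|_0P^{O_j(1)}.\]

Split $u$ into classes modulo $4Mq$, so that $G(v)$ is constant, and complete the square:
\[m+uv=x^2+\Delta,\qquad x=\sqrt\alpha\,u+\frac\rho{2\sqrt\alpha},\qquad\Delta=m-\frac{\rho^2}{4\alpha}\ll P^6.\]
Put $\nu=4Mq\sqrt\alpha\asymp\beta$ and $X=\sqrt\alpha\,U=TP^{O(1)}$. For each $\rho$ and each class of $u$, the variable $x$ runs over a coset of $\Lambda$ in $\Lambda^*$. There are $O(\beta P^3)$ such pairs, and each coset arises $O(P^3)$ times. By Cauchy--Schwarz and Lemma \ref{theta}, the total is
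\[\ll\|V\|_0P^{O(1)}\frac N{U\sqrt T}\,\beta\,T^{\frac12+\frac7{64}}\ll\|V\|_0P^{O(1)}\beta N^{\frac12}T^{\frac7{64}}.\]
As $0.37+\frac7{64}<\half$, we have proved the following.

\begin{prop}\label{rational}
Suppose $g$ does not have CM, $M\beta^2\in\Z$ and $0<\beta\le T^{0.37}$. Then $\Sigma(\beta,N)\ll_M\|V\|_4(NT)^{1/2}T^{-\delta}$.
\end{prop}

\subsection{Complex Multiplication}

Let $f=g$ have trivial character and come from a unitary Hecke character $\psi$ of an imaginary quadratic field $E$. Let $\sigma$ be the non-trivial automorphism of $E$, and let $F$ be the newform attached to $\psi/\psi^\sigma$. It has weight $2k-1$ and real coefficients. Let $q_1$ and $q_2$ be the conductors of $\zeta_E(s)=\sum r_E(n)n^{-s}$ and $L(s,F)$. Comparing Euler factors gives
\[\sum_n\lambda_f(n)^2n^{-s}=\zeta_E(s)L(s,F)H(s),\qquad H(s)=\prod_pH_p(s).\]
Here $H_p(s)=1-p^{-2s}$ for $p\nmid q$. For $p\mid q$, the factor $H_p$ is a rational function of $p^{-s}$ with no zeros or poles in $\real s>0$.

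Fix $V$ and $\beta<0$ with $\beta^2$ rational. Lemma \ref{mellin} and the functional equation of $L(s,F)$ show that $\Sigma^*(\beta,N)=c\,T^{1/2}J+O(T^{1+\eps})$ with $c\ne0$, where
\[J=\int\zeta_E(\half+it)L(\half-it,F)H(\half+it)\,\xi^{-it}W(t/T)\,dt,\qquad\xi=q_2\beta^2/4,\quad W(y)=y^{1/2}V(y/\pi).\]
We evaluate $J$ in three steps.

\emph{Truncating $H$.} The Dirichlet series of $\prod_{p\mid q}H_p$ may be cut at $T^\eta$ with error $O(T^{-\eta/3})$. The remaining factor is $\sum_{(d,q)=1}\mu(d)d^{-1-2it}$. By the classical zero-free region it may be cut at $\exp(\log^3T)$ with error $O(1/T)$. Let $\mathcal T(t)$ be the part of this truncated sum with $d>T^\eta$, and let $j=\lceil1/\eta\rceil$.

The Montgomery--Vaughan mean value theorem gives $\int_{t\asymp T}|\mathcal T|^{2j}\ll T^\eps$. So $|\mathcal T|\le T^{-1/(8j)}$ outside a set of measure $O(T^{1/4+\eps})$. On that set we use $\zeta_E(\half+it)\ll T^{1/3+\eps}$, Cauchy--Schwarz, and the mean square of $L(\half+it,F)$. Its contribution is $O(T^{23/24+\eps})$. Off that set, the mean squares of both factors give $O(T^{1-\delta})$. Thus $H$ may be replaced by a Dirichlet polynomial of length $T^{3\eta}$.

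\emph{A twisted moment.} Consider $J$ with $H$ omitted and $\xi$ replaced by a reduced fraction $a/b$. The approximate functional equation expresses $\zeta_E(\half+it)L(\half-it,F)$, up to a negligible error, as
\[\sum_{n_1,n_2}\frac{r_E(n_1)\lambda_F(n_2)}{\sqrt{n_1n_2}}\Big\{\Big(\frac{n_2}{n_1}\Big)^{it}\mathcal V_t^+(n_1n_2)+\epsilon\Big(\frac{q_2n_1}{q_1n_2}\Big)^{it}\mathcal V_t^-(n_1n_2)\Big\}.\]
Here $\epsilon=\pm1$, and the $\mathcal V_t^\pm$ are smooth cut-offs at $t^2$ that do not oscillate in $t$. We treat the first sum. The second is the same with $q_2b/(q_1a)$ in place of $a/b$.

The diagonal $an_1=bn_2$ has Dirichlet series $\sum_nr_E(bn)\lambda_F(an)(abn^2)^{-1/2-s}$. This is $L(1+2s,F)^2$ times an Euler product that converges absolutely for $\real s>-\frac14$. Let $\mathfrak m(a/b)\ll(ab)^{-1/2+\eps}$ be its value at $s=0$. A contour shift shows that the diagonal contributes $\mathfrak m(a/b)\,T\int W+O((ab)^{O(1)}T^{3/4})$.

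After integration over $t$, the terms with $an_1-bn_2=h\ne0$ are negligible unless $|h|\le(ab)^{O(1)}T^\eps$ and $n_1,n_2=(ab)^{O(1)}T^{1+O(\eps)}$. Write $r_E=1*\chi_E$, partition both variables smoothly, and fix the smaller one, $d$. We are left with smooth sums of $\lambda_F(n_2)$ over classes to a modulus dividing $adq_1$. The common factor of the class and the modulus divides $aq_1h$. Voronoi summation and Weil's bound estimate each such sum by $(ab)^{O(1)}d^{1/2}T^\eps$. So the off-diagonal contributes $O((ab)^{O(1)}T^{3/4+\eps})$.

\emph{The constant.} Sum over the coefficients of the truncated $H$. The main terms converge absolutely, by the bound for $\mathfrak m$. We get
\[J=\mathcal M(\xi)\,T\int W+o(T),\qquad\mathcal M(\xi)=\mathcal M^+(\xi)+\epsilon\,\mathcal M^-\Big(\frac{q_2}{q_1\xi}\Big),\qquad\mathcal M^\pm(\xi)=\prod_p\mathfrak m_p^\pm(v_p(\xi)).\]
Here $\mathfrak m_p^\pm(v)$ is the mean value of the periodic function $\zeta_{E,p}(\half+it)L_p(\half-it,F)H_p(\half\pm it)p^{-ivt}$. For $p\nmid q$,
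\[\mathfrak m_p^\pm(0)=1+\frac{2\lambda_F(p)}p+O(p^{-2}),\qquad\mathfrak m_p^\pm(1)=\frac{\lambda_F(p)+O(1/p)}{\sqrt p},\qquad\mathfrak m_p^\pm(-1)=\frac{r_E(p)+O(1/p)}{\sqrt p}.\]
By Hecke's prime number theorem, the product of $\mathfrak m_p^\pm(0)$ over large $p$ converges to a non-zero limit. For each $p$ some $\mathfrak m_p^+(v)$ is non-zero, because these numbers are the Fourier coefficients of a non-zero function. Hence $\mathcal M^+(\xi_0)\ne0$ for some rational $\xi_0>0$.

For large distinct primes $p,p'$ that split in $E$, we then have
\[\half\sqrt{pp'}\,\mathcal M(\xi_0p/p')=\mathcal M^+(\xi_0)\lambda_F(p)+\epsilon\,\mathcal M^-\Big(\frac{q_2}{q_1\xi_0}\Big)\lambda_F(p')+o(1).\]
By Hecke's equidistribution theorem we can arrange that $\lambda_F(p)>1$, that $\lambda_F(p')$ is as small as we like, and that $p/p'$ is close to any given positive number. So $\mathcal M$ is non-zero on a dense set.

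\begin{prop}\label{cm}
Let $f=g$ have CM and trivial character. For fixed $V$ and fixed $\beta\ne0$ with $\beta^2\in\Q$,
\[\Sigma^*(\beta,N)=\kappa(\beta)N^{3/4}\int y^{1/2}V(y)\,dy+o(N^{3/4}).\]
The set of such $\beta$ with $\kappa(\beta)\ne0$ is dense in $\R$.
\end{prop}

\section{The Main Theorem and its Corollaries}

The propositions of section 3 combine as follows.

\begin{mt}
Let $f$ and $g$ be holomorphic newforms of weights $k\ge3$ and $l\ge2$, of any levels and characters. Let $V$ be smooth and supported in $[1,2]$.
\begin{enumerate}
\item[(i)] For any $\beta_0>0$, uniformly for real $|\beta|\ge\beta_0$ and $N\ge1$,
\[\sum_{n\le N}\lambda_f(n)\lambda_g(n)e(\beta\sqrt n)\ll_{\beta_0}|\beta|^{1/2}N^{3/4+\eps}.\]
\item[(ii)] If $g$ does not have CM and $\beta^2$ is a positive rational, then for an absolute $\delta>0$,
\[\sum_n\lambda_f(n)\lambda_g(n)e(\beta\sqrt n)V(\sqrt{n/N})\ll_\beta\|V\|_4N^{3/4-\delta}.\]
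\item[(iii)] If $f=g$ has CM and trivial character, and $\beta^2$ is a positive rational, then the sum in {\rm(ii)} equals $\kappa(\beta)N^{3/4}\int y^{1/2}V(y)dy+o(N^{3/4})$. We have $\kappa(\beta)\ne0$ on a dense set, so the exponent $3/4$ in {\rm(i)} cannot be lowered.
\end{enumerate}
\end{mt}
\begin{proof}
For (i) we may assume that $N$ is large and $|\beta|\le\sqrt N$. Proposition \ref{uniform} and \eqref{mobius} give
\begin{equation}\label{smooth}
\Sigma^*(\beta,N)\ll\|V\|_4|\beta|^{1/2}N^{3/4}T^\eps.
\end{equation}
At a cost $O(N^{3/4+\eps})$, replace the condition $n\le N$ by the weight $\Omega(\sqrt{n/N})$, where $\Omega$ is the indicator of $[-1,1]$ smoothed at scale $N^{-1/4}$. Its Fourier transform $\hat\Omega(s)$ has $L^1$ norm $O(\log N)$ and is negligible for $|s|>N^{1/3}$. Make a smooth dyadic partition of the range of $n$, and apply Fourier inversion to $\Omega$. Then (i) follows from \eqref{smooth} at the frequencies $\beta+s/\sqrt N$.

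For (ii), Proposition \ref{rational} handles the terms $d\le N^{0.18}$ of \eqref{mobius}. A range $D<d\le2D$ with $D\ge N^{0.18}$ contributes
\[\ll N^\eps\sum_{n\asymp N/D^2}\Big|\sum_{D<d\le2D}\mu(d)\chi(d)e(\beta d\sqrt n)V(d\sqrt{n/N})\Big|.\]
Apply Cauchy--Schwarz in $n$, and then van der Corput's bound $\sum_{n\asymp N'}e(\beta h\sqrt n)\ll h^{1/2}N'^{1/4}+h^{-1/2}N'^{3/4}$ for $h\ge1$. The result is
\[\ll\|V\|_1N^\eps\big(ND^{-3/2}+N^{5/8}+N^{7/8}D^{-1}\big)\ll\|V\|_1N^{0.73+\eps}.\]
Part (iii) is Proposition \ref{cm}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
Write $\lambda=\lambda_f$ and $L=X^\eta$, and recall that $Y\asymp\sqrt X$. Let $w$ be smooth, supported in $[X/L,X]$ and equal to $1$ on $[2X/L,X-X/L]$, with $w^{(j)}\ll_j(L/X)^j$.

\emph{Smoothing in $n$.} We claim that inserting $w(n)$ changes $S_f(X,Y)$ by $O(X^{1+\eps}L^{-1/4})$. By partial summation it suffices to bound the contribution of an interval $I$ inside $[1,2X/L]$ or $[X-X/L,X]$. Put $S_I(\xi)=\sum_{n\in I}\lambda(n)e(n\xi)$. By orthogonality and \eqref{classical},
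\[\sum_{h\le Y}\sum_{n\in I}\lambda(n)\lambda(n+h)\ll X^{\frac12+\eps}\int_{-1/2}^{1/2}|S_I(\xi)|\min(Y,|\xi|^{-1})\,d\xi.\]
In the first case, $S_I\ll X^\eps(X/L)^{1/2}$ suffices. In the second, Gallagher's lemma gives, for $1\le H\le Y$,
\[\int_{|\xi|\le1/2H}|S_I|^2\ll\frac1{H^2}\int\Big|\sum_{n\in I\cap(x,x+H]}\lambda(n)\Big|^2dx\ll\frac{X^{1+\eps}}{H\sqrt L}.\]
The last bound is trivial for $H\le\sqrt L$. For larger $H$ it follows from \eqref{jutila}, using the second estimate of \eqref{classical} near the ends of $I$. Cauchy--Schwarz on dyadic ranges of $\xi$ now proves the claim.

\emph{Smoothing in $h$.} Let $Y_1=X^{3/10}$. Let $\phi$ be the convolution of $\mathbf 1_{[-Y,Y]}$ with $Y_1^{-1}\phi_0(\cdot/Y_1)$, where $\phi_0$ is an even bump function of mass $1$. Put
\[\mathcal D=\sum_n\sum_{h\in\Z}\lambda(n)\lambda(n+h)w(n)\phi(h).\]
By \eqref{blomer}, replacing $\phi$ by $\mathbf 1_{[-Y,Y]}$ costs $O(L^{O(1)}X^{0.91})$. The shift $-h$ is the shift $h$ with weight $w(n+h)$. We apply \eqref{blomer} again to the weight $w(n+h)-w(n)$, which has size $O(LY/X)$. Thus
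\begin{equation}\label{sym}
\mathcal D=2S_f(X,Y)+\mathfrak c_fX+O(X^{1-\delta}).
\end{equation}

\emph{The main term.} Apply the untwisted Voronoi formula \cite[Appendix A]{KMV} in both variables:
\[\mathcal D=\frac{4\pi^2}q\sum_{r,r'}\lambda(r)\lambda(r')\iint w(x)\phi(h)J_{k-1}\big(4\pi\sqrt{rx/q}\big)J_{k-1}\big(4\pi\sqrt{r'(x+h)/q}\big)\,dx\,dh.\]
Integration by parts in $h$ restricts to $r'\le X^{2/5+\eps}$. Then $r'h/x=o(1)$. If $r\ne r'$, each phase in $x$ has derivative $\gg|\sqrt r-\sqrt{r'}|/\sqrt x$, so the term is negligible.

For $r=r'$, take the leading asymptotic of each Bessel function and linearize $\sqrt{x+h}$ in $h$. The relative error is $O(L^2\sqrt{r/X})$, which costs $O(L^2X^{9/10+\eps})$ in all. The part in which the two phases add is negligible. Integrating over $h$ gives
\[\mathcal D=\frac1\pi\sum_{r\le X^{2/5+\eps}}\frac{\lambda(r)^2}r\int w(x)\,\hat\phi_0\Big(Y_1\sqrt{\frac r{qx}}\Big)\sin\Big(2\pi Y\sqrt{\frac r{qx}}\Big)dx+O(X^{1-\delta}).\]
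Each integral is $O(X/\sqrt r)$, so the terms $r>L^2$ contribute $O(X/L)$. The same is true in the series for $XC_f(Y^2/X)$. For $r\le L^2$ we may replace $w\hat\phi_0$ by $\mathbf 1_{[0,X]}$ at a total cost $O(X^{1+\eps}/L)$. With \eqref{sym}, this proves the asymptotic formula.

\emph{H\"older continuity.} A change of variables gives
\[C_f(q\beta^2)=-\frac{\mathfrak c_f}2+\frac{\beta^2}\pi\sum_n\frac{\lambda(n)^2}n\int_\beta^\infty\sin(2\pi b\sqrt n)\frac{db}{b^3}.\]
Consider the tempered distribution $\mathcal P(\beta)=\sum_n\lambda(n)^2n^{-1}\sin(2\pi\beta\sqrt n)$. Split it smoothly into dyadic blocks $\mathcal P_N$ with $n\asymp N$. By \eqref{smooth}, locally uniformly for $\beta>0$,
\begin{equation}\label{blocks}
\mathcal P_N^{(j)}(\beta)\ll N^{j/2-1/4+\eps}\qquad(j=0,1).
\end{equation}
Use $j=1$ for $N\le|\beta-\beta'|^{-2}$ and $j=0$ otherwise. This gives $\mathcal P(\beta)-\mathcal P(\beta')\ll|\beta-\beta'|^{1/2-\eps}$. Hence $C_f$ is $C^1$, and $C_f'(q\beta^2)$ equals $-\mathcal P(\beta)/(2\pi q\beta^2)$ plus a $C^1$ function. This proves the first item, and reduces the other two to statements about $\mathcal P$ at points $\beta_1>0$ with $\beta_1^2\in\Q$.

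\emph{Rational points.} Suppose $f$ does not have CM, and put $\Delta=|\beta-\beta_1|$. Absorb $e((\beta-\beta_1)\sqrt n)$ into $V$ in part (ii) of the Main Theorem. This gives $\mathcal P_N^{(j)}(\beta)\ll N^{j/2-1/4-\delta}(1+\Delta\sqrt N)^4$. Use this bound for $\sqrt N\le\Delta^{-1-\delta/4}$, and \eqref{blocks} for larger $N$. We obtain $\mathcal P(\beta)-\mathcal P(\beta_1)\ll\Delta^{1/2+\delta/9}$.

Suppose instead that $f$ has CM and $\kappa(\beta_1)\ne0$. Take $V\ge0$, not identically zero. Then
\[\int\mathcal P\Big(\beta_1+\frac s{\sqrt N}\Big)\hat V(s)\,ds=\frac1{2i}\sum_n\frac{\lambda(n)^2}ne(\beta_1\sqrt n)V(\sqrt{n/N}).\]
By part (iii) of the Main Theorem, the right side has size $\asymp N^{-1/4}$. On the left, $\int\hat V=V(0)=0$, and the part of $\mathcal P$ away from $\beta_1$ contributes negligibly because $\mathcal P$ is tempered. If $\mathcal P(\beta)-\mathcal P(\beta_1)$ were $o(\Delta^{1/2})$, the left side would be $o(N^{-1/4})$. This is a contradiction.
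\end{proof}

\begin{proof}[Proof of Corollary \ref{c2}]
By symmetry we may assume that $g$ does not have CM. Let $Q$ be the conductor of $L(s,f\times g)=\sum b(n)n^{-s}$. By the functional equation \cite[\S5.11]{IK} and Stirling's formula, there is a real-valued analytic function
\[Z(t)=c_0\big(1+O(1/t)\big)Q^{it/2}\Big(\frac t{2\pi e}\Big)^{2it}L(\half+it,f\times g),\qquad|c_0|=1.\]
Take $\beta=-2Q^{-1/4}$, and fix $V\ge0$, not identically zero.

Suppose $Z$ does not change sign on $[\pi T,2\pi T]$. Then the integral in Lemma \ref{mellin} has absolute value
\[\gg T^{1/2}\int|L(\half+it,f\times g)|V(t/\pi T)\,dt\gg T^{3/2}.\]
For the last step, drop the absolute value and replace the $L$-function by its Dirichlet series, smoothly truncated at $T^5$. Only the term $n=1$ survives the integration. So $|\sum b(n)K(n)|\gg T^{3/2}$.

On the other hand, comparing Euler factors at $p\mid q$ gives
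\[L(s,f\times g)=\sum_{\ell\mid q^\infty}\frac{h(\ell)}{\ell^s}\cdot L(2s,\chi)\sum_n\frac{\lambda_f(n)\lambda_g(n)}{n^s},\qquad h(\ell)\ll\ell^\eps.\]
Therefore $\sum b(n)K(n)=\sum_{\ell\mid q^\infty}h(\ell)\Sigma(\beta\sqrt\ell,N/\ell)$. By Proposition \ref{uniform}, the terms $\ell>T^\eta$ contribute $O(T^{3/2-\delta})$. The number $\beta^2=4/\sqrt Q$ is either rational or a quadratic irrational. So Proposition \ref{rational} or Proposition \ref{irrational} bounds the remaining terms by $O(T^{3/2}(\log T)^{-\delta})$. This is a contradiction for large $T$, and so $Z$ changes sign.
\end{proof}

\end{document}
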